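\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\NN{\mathbb{N}}
\def\TT{\mathbb{T}}
\def\HH{\mathcal{H}}
\def\id{\mathrm{id}}
\def\dist{\mathrm{dist}}
\def\IM{\mathrm{Im}\,}
\def\eps{\varepsilon}
\def\endpf{\hbox{\vrule height1.5ex width.5em}}

\begin{document}
\title{\bf The equivalence problem for a real surface at a hyperbolic
CR singular point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M\subset\CC^2$ be a real analytic surface with a non-exceptional
hyperbolic CR singular point at $0$, not formally equivalent to a
quadric. We first attach to $(M,0)$ a sequence of connection spaces,
and prove that its tail is a complete holomorphic invariant within the
formal class of $M$. We then show that tails cannot be avoided. For
every hyperbolic Bishop invariant we construct formally equivalent
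surfaces $M_c$, $c\in[0,1]^{\NN}$, two of which are biholomorphic
exactly when their parameters eventually agree. Hence, unlike elliptic
points, hyperbolic points cannot be classified by any normal form or
system of moduli that depends measurably on the Taylor coefficients.
\end{abstract}

\section{Introduction}

Let $M$ be a real analytic submanifold of $\CC^{n+1}$. A point $p\in M$
is CR singular when the dimension of the complex tangent space of $M$ is
not constant near $p$. The local equivalence problem asks for invariants
that decide whether two germs $(M,p)$ are biholomorphic. For Levi
non-degenerate hypersurfaces it is answered by the normal form of
Chern-Moser [CM]. The basic CR singular case, introduced by Bishop
[Bis], is that of a surface in $\CC^2$ given by
\begin{equation}\label{bishop}
w=|z|^2+\gamma(z^2+\bar z^2)+O(|z|^3),\qquad 0\le\gamma\le\infty,
\end{equation}
where the quadratic part is read as $z^2+\bar z^2$ when $\gamma=\infty$.
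The origin is elliptic if $\gamma<1/2$, parabolic if $\gamma=1/2$, and
hyperbolic if $\gamma>1/2$. In the last case we write
$1/\gamma=2\cos(\alpha/2)$ with $0<\alpha\le\pi$, and $\gamma$ is called
exceptional if $\alpha/\pi$ is rational.

At elliptic points the problem is solved, and the formal invariants are
the only ones. This is due to Moser-Webster [MW] for $0<\gamma<1/2$, and
to Moser [Mos] and Huang-Yin [HY1] for $\gamma=0$. In [HY2], Huang-Yin
carried Moser's theorem over to the submanifolds $w=|z|^2+O(|z|^3)$ of
$\CC^{n+1}$: the formal class of the quadric is a single holomorphic
class. Our starting point is the question of how a formal class splits
into holomorphic classes when no theorem of this kind holds.

This happens at non-exceptional hyperbolic points. There Moser-Webster
found all the formal invariants, and showed that the normalization may
diverge. Gong [Gon2] showed that it may diverge even when $M$ lies in a
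real hyperplane. The formal class of the quadric is a single holomorphic
class when $\alpha$ satisfies a Diophantine condition [Gon1], but not in
general [Gon3]; see Chen [Che] on the sharpness of the Brjuno condition.
In all the other formal classes, Stolovitch-Zhao [SZ] found Cantor
families of holomorphic curves meeting $M$ along hyperbolas. Functional
moduli of the kind introduced by \'Ecalle and Voronin [Vor] were
obtained by Ahern-Gong [AG] for a class of parabolic points, and by
Klime\v s-Stolovitch [KS] for flattened exceptional points. (See the
survey of Gong-Stolovitch [GS].) For a general hyperbolic point, to our
knowledge, no complete invariant has been found, and it has not been
known whether a holomorphic normal form can exist.

In this paper we answer both questions. Let $M$ be non-exceptional
hyperbolic and not formally equivalent to a quadric. We show that its
formal normalization, whether or not it converges, is realized in a
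canonical way on a sequence of real hypersurfaces shrinking to $0$ in
the complexification of $M$. This gives parametrized tori $F_j$ in the
complexification. The {\it connection space}
$\HH_j(M)\subset L^2(\TT^2)\oplus L^2(\TT^2)$ is the closure of the set
of pairs $(P\circ F_j,P\circ F_{j+1})$, where $P$ runs over the Laurent
polynomials. It records how holomorphic functions continue from one
torus to the next, and it plays the part of a Stokes matrix. The
sequence $\HH_j(M)$ is well defined up to finitely many terms and up to
a fixed half-turn $\iota$ of $\TT^2$. The details are in \S4.

\bigskip
{\bf Theorem 1}: {\it Let $M,M'\subset\CC^2$ be formally equivalent real
analytic surfaces with a non-exceptional hyperbolic CR singular point at
$0$. Assume that they are not formally equivalent to a quadric. Then
$(M,0)$ and $(M',0)$ are holomorphically equivalent if and only if
either $\HH_j(M')=\HH_j(M)$ for all large $j$, or
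$\HH_j(M')=\iota\HH_j(M)$ for all large $j$.}
\bigskip

The invariant in Theorem 1 is a sequence of which no single term is an
invariant. The next theorem shows that this is forced by the problem
itself. We identify a surface $w=\Phi(z,\bar z)$ with the sequence of
Taylor coefficients of $\Phi$, so that it makes sense to speak of Borel
maps and Borel families.

\bigskip
{\bf Theorem 2}: {\it Let $1/2<\gamma\le\infty$. There is a Borel family
$M_c$, $c\in[0,1]^{\NN}$, of real analytic surfaces with Bishop
invariant $\gamma$, all in one formal class, such that $(M_c,0)$ and
$(M_{c'},0)$ are holomorphically equivalent if and only if $c_k=c'_k$
for all large $k$. Each $M_c$ can be holomorphically flattened. If
$\gamma$ is non-exceptional, the formal class can be any class other
than that of the quadric.}
\bigskip

By a {\it complete set of invariants} for a class of germs we mean a
Borel map into $\CC^{\NN}$ whose fibers are the holomorphic equivalence
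classes. The coefficients of a normal form, convergent or not, would be
an example. Write $E_1$ for the relation of eventual equality on
$[0,1]^{\NN}$. Recall that a Borel reduction of an equivalence relation
$E$ to another one $E'$ is a Borel map $f$ such that $xEy$ if and only
if $f(x)E'f(y)$.

\bigskip
{\bf Corollary 3}: {\it (I). For $\gamma\ne1/2$, the real analytic
surfaces (\ref{bishop}) with Bishop invariant $\gamma$ have a complete
set of invariants if and only if $\gamma<1/2$.

(II). For $\gamma>1/2$, their holomorphic equivalence has no Borel
reduction to the orbit relation of a Borel action of a Polish group.
Thus there is no normal form even up to the action of such a group.

(III). On each formal class covered by Theorem 1, holomorphic
equivalence and $E_1$ are Borel reducible to each other.}
\bigskip

Theorem 2 implies that there is no complete set of invariants for CR
singular submanifolds of codimension two in any $\CC^{n+1}$ (Remark
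5.3). Theorem 1 does not cover exceptional points or the formal class of
the quadric. Also, we show that the terms $\HH_j$ can be varied
independently, but we do not describe all the sequences that occur.

Theorem 1 rests on a rapid iteration with complex frequencies. Such
iterations go back to Arnold [Arn], and were developed by Risler [Ris],
Carminati-Marmi-Sauzin [CMS] and Krikorian [Kri], among others. For
pairs of involutions and real frequencies the iteration is carried out
in [SZ]. For Theorem 2 we modify the normal form near infinitely many
resonances, and recover holomorphic coordinates from the
Newlander-Nirenberg theorem. This way of realizing moduli is familiar
from Martinet-Ramis [MR], and periodic points are used as obstructions
in [MW] and [Gon2]. Borel reductions were applied to the classification
of complex manifolds by Hjorth-Kechris [HK].

\section{The formal normal form and its automorphisms}

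We first recall the facts that we need from [MW] (see also [GS]). Let
$M$ have a hyperbolic point at $0$. The two projections of its
complexification to $\CC^2$ are two-sheeted branched coverings. Denote
their deck transformations by $\tau_+$ and $\tau_-$, and denote by
$\rho$ the antiholomorphic involution fixing $M$. There are coordinates
$(\xi,\eta)$ on the complexification in which
\begin{equation}\label{triple}
\rho(\xi,\eta)=(\bar\xi,\bar\eta),\qquad
\tau_+=(e^{i\alpha/2}\eta,\ e^{-i\alpha/2}\xi)+O(2),\qquad
\tau_-=\rho\tau_+\rho .
\end{equation}
We always use such coordinates. A convergent or formal map is called
{\it real} if it commutes with $\rho$.

\medskip
{\bf (A)}. Two surfaces are holomorphically (formally) equivalent if and
only if their involutions $\tau_+$ are conjugate by a real convergent
(formal) map. Every holomorphic involution $\tau_+$ as in (\ref{triple})
comes from a surface, namely the image of $\RR^2$ under
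$(\xi+\xi\circ\tau_+,\ \xi\cdot(\xi\circ\tau_+))$.

\medskip
{\bf (B)}. If $\tau_+$ and $\tau_-$ both preserve a holomorphic function
$\xi\eta+O(3)$, then the surface can be holomorphically flattened, that
is, mapped into $\IM w=0$.

\medskip
{\bf (C)}. If $\gamma$ is non-exceptional, then a real formal map
conjugates $\tau_\pm$ to
\begin{equation}\label{model}
T_\pm(\xi,\eta)=(e^{\pm i\omega/2}\eta,\ e^{\mp i\omega/2}\xi),
\end{equation}
where $\omega$ is a real formal power series in $\xi\eta$ with constant
term $\alpha$. The series is constant if and only if $M$ is formally
equivalent to the quadric.

\medskip
If $\omega$ is not constant, write
$\omega-\alpha=\nu\,(\xi\eta\,g(\xi\eta)^2)^s$, where $\nu=\pm1$,
$s\ge1$, and $g$ is a real series with $g(0)\neq0$. Conjugating by
$(\xi,\eta)\mapsto g(\xi\eta)(\xi,\eta)$, we arrange that
\begin{equation}\label{omega}
\omega=\alpha+\nu(\xi\eta)^s .
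\end{equation}
From now on $T_\pm$ are the involutions given by (\ref{model}) and
(\ref{omega}). In \S\S2--4, $\gamma$ is non-exceptional. A {\it marking}
of $M$ is an invertible real formal map $\psi$ with
$\tau_\pm\psi=\psi T_\pm$.

\medskip
{\bf Lemma 2.1:} {\it The linear part of a real conjugacy between two
involutions of the form (\ref{triple}) is a real scalar. If $\psi$ is a
marking, then the only other marking is $\psi\circ(-\id)$.}

\medskip
{\it Proof of Lemma 2.1:} The linear part commutes with
$S=\mathrm{diag}(e^{i\alpha},e^{-i\alpha})$, which is the linear part of
$\tau_+\tau_-$. Hence it is diagonal. It also commutes with the linear
part of $\tau_+$, and so it is scalar.

Let $A$ be an invertible real formal map commuting with $T_\pm$. The map
$T_+T_-=(e^{i\omega}\xi,e^{-i\omega}\eta)$ is the product of $S$ and a
commuting map tangent to the identity. By the Jordan decomposition on
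each space of jets, $A$ commutes with $S$. Thus
$A=(\xi a(I),\eta b(I))$, where $I=\xi\eta$ and $a,b$ are real series.
The relation $AT_+=T_+A$ gives
$$a/b=\exp\big(\tfrac{i\nu}{2}\,I^s((ab)^s-1)\big).$$
The left side has real coefficients, so the exponent vanishes. Hence
$a=b$ and $a^{2s}=1$, which means that $A=\pm\id$. $\endpf$

\medskip
We will use the double covering
$$\Pi:\CC^*\times(\CC/2\pi\ZZ)\to(\CC^*)^2,\qquad
\Pi(t,\theta)=(te^{i\theta},te^{-i\theta}).$$
On it $\omega=\alpha+\nu t^{2s}$, and $(\omega,\theta)$ are local
coordinates. In these coordinates $T_\pm$ keep $t$ fixed and are affine:
\begin{equation}\label{affine}
T_\pm(\omega,\theta)=(\omega,\ \pm\omega/2-\theta),\qquad
\rho(\omega,\theta)=(\bar\omega,-\bar\theta).
\end{equation}
Small vectors are added to points, and derivatives are taken, in the
coordinates $(\omega,\theta)$. We write
$L_\pm(u^1,u^2)=(u^1,\pm u^1/2-u^2)$ for the derivative of $T_\pm$.

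\section{Normalization along a real hypersurface}

For a small $r>0$, put $\kappa=r^{4s}$. We call $r$ {\it admissible} if
\begin{equation}\label{dio}
\dist(k\omega,2\pi\ZZ)\ge\kappa k^{-2}\quad\hbox{for all }k\ge1
\hbox{ and all }\omega\in\CC\hbox{ with }|\omega-\alpha|=r^{2s}.
\end{equation}
The distance from a real number to this circle is attained at one of the
points $\alpha\pm r^{2s}$. So (\ref{dio}) has to be checked only at
these two points. The values of $r^{2s}$ in an interval $[x,2x]$ for
which it fails have measure $O(x^2)$. Hence there are arbitrarily small
admissible radii.

Fix a small admissible $r$. For $0\le h\le\kappa$ and $1/2\le W\le2$,
set
$$D_\pm(h,W)=\big\{(t,\theta):\ \big||t|^{2s}-r^{2s}\big|\le h,\ \
|\IM(\theta\mp\omega/4)|\le W\big\},$$
and $D(h,W)=D_+(h,W)\cup D_-(h,W)$. The set $D_\pm(h,W)$ is invariant
under $T_\pm$. For a $\CC^2$-valued function $u$ on $D(h,W)$, define
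$$\partial_\pm u=u\circ T_\pm-L_\pm u\quad\hbox{on }D_\pm(h,W).$$
A pair $f_\pm$ of $\CC^2$-valued functions on $D_\pm(h,W)$ is called a
{\it cocycle} if $f_\pm\circ T_\pm+L_\pm f_\pm=0$. The pair
$\partial_\pm u$ is always a cocycle. We write $v_k$ for the coefficient
of $e^{ik\theta}$ in $v$, and $v^{\le N}$ for the sum of the terms with
$|k|\le N$. Constants $C$ do not depend on $r$.

\medskip
{\bf Lemma 3.1:} {\it Let $f_\pm$ be a cocycle on $D_\pm(h,W)$ that is
holomorphic in $\theta$, with $|f_\pm|\le\eps$. Suppose that
$N^3h\le\kappa/2$, or that $h=0$ and $N=\infty$. Then the equations
$\partial_\pm u=f_\pm^{\le N}$ have a unique solution $u=u^{\le N}$, and
$$|u|\le C\kappa^{-2}\delta^{-5}\eps\quad\hbox{on }D(h,W-\delta).$$
If $f_\pm$ are holomorphic in $(t,\theta)$, so is $u$.}

\medskip
{\it Proof of Lemma 3.1:} We solve, in the modes $|k|\le N$, the
equations
\begin{equation}\label{comp}
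u^1\circ T_\pm-u^1=f^1_\pm,\qquad
u^2\circ T_\pm+u^2=f^2_\pm\pm u^1/2 .
\end{equation}
Each has the form $v\circ T_\pm-\lambda v=g_\pm$, with $\lambda=1$ and
$\lambda=-1$ respectively. The cocycle condition gives
$g_\pm\circ T_\pm=-\lambda g_\pm$ for the first equation, and also for
the second once the first is solved.

For $k=0$ the first equation is empty. The second gives
$u^1_0=f^2_{-,0}-f^2_{+,0}$ and $u^2_0=(f^2_{+,0}+f^2_{-,0})/4$. For
$k\ne0$ we get the two equations
$$e^{\mp ik\omega/2}v_{-k}-\lambda v_k=g_{\pm,k}.$$
By the symmetry of $g_\pm$, they are equivalent to the two equations for
$-k$. They have a unique solution $(v_k,v_{-k})$, and for both signs of
$k$ we have
\begin{equation}\label{sol}
v_{-k}=\frac{g_{-,k}-g_{+,k}}{2i\sin(k\omega/2)} .
\end{equation}
Indeed, $\dist(k\omega,2\pi\ZZ)\ge\kappa k^{-2}/2$ for $0<|k|\le N$, by
(\ref{dio}) and the assumption on $N$. With $\beta=|\IM\omega|/4$, this
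yields
$$|\sin(k\omega/2)|\ge C^{-1}\kappa k^{-2}e^{2\beta|k|}.$$
On the other hand $|f_{\pm,k}|\le\eps e^{-(W-\beta)|k|}$. Applying
(\ref{sol}) to both equations in (\ref{comp}), we obtain
$$|u_k|\le C\kappa^{-2}k^4\eps\,e^{-(W+\beta)|k|}.$$
Since $|\IM\theta|\le W+\beta-\delta$ on $D(h,W-\delta)$, the estimate
follows by summation. $\endpf$

\medskip
Notice that $u$ is controlled on the union of the two strips. For this
reason the imaginary part of $\omega$ causes no loss of domain in the
iteration below.

\medskip
{\bf Proposition 3.2:} {\it Let $r$ be admissible and sufficiently
small, and let $0<\eps\le\kappa^{100}$. Let $\tau_\pm=T_\pm+f_\pm$ be
holomorphic on $D_\pm(\kappa,2)$, with $|f_\pm|\le\eps$ and
$\tau_\pm^2=\id$ where defined. Then there is a $C^1$ map $K$ on
$D(0,1)$, holomorphic in $\theta$, such that
\begin{equation}\label{conj}
\tau_\pm K=KT_\pm\quad\hbox{on }D_\pm(0,1)
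\end{equation}
and $\|K-\id\|_{C^1}\le\eps^{1/2}$. It is the only solution of
(\ref{conj}) that is holomorphic in $\theta$ and satisfies
$|K-\id|\le\kappa^{10}$.}

\medskip
{\it Proof of Proposition 3.2:} Set
$$\eps_n=\eps^{(3/2)^n},\quad h_n=\eps_n^{0.1},\quad
\delta_n=\eps_n^{0.01},\quad N_n=\eps_n^{-0.025},$$
and let $W_0=2$, $W_{n+1}=W_n-3\delta_n$. For small $r$ we have
$$\delta_n\le\kappa,\quad N_n^3h_n\le\kappa/2,\quad h_{n+1}\le h_n/4,
\quad W_n\ge3/2 .$$
Suppose that at the $n$-th stage we have involutions
$\tau_\pm^{(n)}=T_\pm+f_\pm$ with $|f_\pm|\le\eps_n$ on
$D_\pm(h_n,W_n)$. We drop the signs from the notation. By the Cauchy
estimates, $|df|\le C\eps_n^{0.9}$ on $D_\pm(3h_n/4,W_n-\delta_n)$. The
identity $(\tau^{(n)})^2=\id$ reads $Lf+f\circ\tau^{(n)}=0$. Hence the
cocycle $\tilde f=(f-Lf\circ T)/2$ satisfies
$$|f-\tilde f|=\tfrac12\big|L(f\circ T-f\circ\tau^{(n)})\big|
\le C\eps_n^{1.9}\quad\hbox{on }D_\pm(h_n/2,W_n-2\delta_n).$$
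On the same set,
$$|\tilde f-\tilde f^{\le N_n}|\le
C\eps_n\delta_n^{-1}e^{-N_n\delta_n}\le\eps_n^2 .$$
Let $u$ be the solution of $\partial u=\tilde f^{\le N_n}$ given by
Lemma 3.1. Then $|u|\le\eps_n^{0.9}$ on $D(h_n,W_n-\delta_n)$, and
$|du|\le C\eps_n^{0.8}$ on $D(h_n/2,W_n-2\delta_n)$.

Put $\Phi_n=\id+u$. Since $|u|$ is much smaller than $h_n$, the
involution
$$\tau^{(n+1)}=\Phi_n^{-1}\tau^{(n)}\Phi_n=T+f'$$
is defined on $D_\pm(h_n/4,W_{n+1})$, and $|f'|\le C\eps_n^{0.9}$ there.
As $T$ is affine, the relation
$\Phi_n\tau^{(n+1)}=\tau^{(n)}\Phi_n$ gives
$$f'=(f-\partial u)+(f\circ\Phi_n-f)-(u\circ\tau^{(n+1)}-u\circ T).$$
Therefore $|f'|\le C\eps_n^{1.7}\le\eps_{n+1}$, and the induction
continues.

The map $\Phi_n$ sends $D_\pm(h_{n+1},W_{n+1})$ into $D_\pm(h_n,W_n)$.
Thus $\Psi_n=\Phi_0\circ\cdots\circ\Phi_{n-1}$ is defined on
$D(h_n,W_n)$, and its derivative is bounded independently of $n$. It
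follows that $|\Psi_{n+1}-\Psi_n|\le C\eps_n^{0.9}$ on
$D(h_{n+1},W_{n+1})$. By the Cauchy estimates,
$|d\Psi_{n+1}-d\Psi_n|\le C\eps_n^{0.75}$ on $D(0,1)$. So on $D(0,1)$
the maps $\Psi_n$ converge to a map $K$ with the stated properties.
Their complex Jacobian matrices converge to a matrix $A$, holomorphic in
$\theta$ and close to the identity, such that
$$(d\tau_\pm\circ K)\,A=(A\circ T_\pm)\,L_\pm .$$

Now let $\tilde K$ be another solution with
$|\tilde K-\id|\le\kappa^{10}$, and put $u=A^{-1}(\tilde K-K)$. The
second derivatives of $\tau_\pm$ are at most $C\eps\kappa^{-2}\le1$ on
$D_\pm(\kappa/2,3/2)$. Subtracting the two equations (\ref{conj}) and
using Taylor's formula, we get $|\partial_\pm u|\le C|u|^2$. Let $m(W)$
be the supremum of $|u|$ on $D(0,W)$. Lemma 3.1, applied to the cocycle
$\partial_\pm u$ with $h=0$ and $N=\infty$, gives
$$m(W-\delta)\le C\kappa^{-2}\delta^{-5}m(W)^2 .$$
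Hence the numbers $m_n=m(\frac12+2^{-n-1})$ satisfy
$m_{n+1}\le C_1\kappa^{-2}32^nm_n^2$ for some constant $C_1$. Then
$e_n=C_1\kappa^{-2}32^{n+1}m_n$ satisfies $e_{n+1}\le e_n^2$ and
$e_0\le C\kappa^8<1$. Thus $u=0$ on $D(0,1/2)$, and so on $D(0,1)$.
$\endpf$

\medskip
We return to a surface $M$ with a marking $\psi$. Write $\psi_l$ for the
Taylor polynomial of $\psi$ of degree $l$, and put $l_0=401s$. We
identify the torus $\{|t|=r,\ \theta\in\RR\}$ with
$\TT^2=(\RR/2\pi\ZZ)^2$ by writing $t=re^{i\varphi}$.

\medskip
{\bf Proposition 3.3:} {\it For every sufficiently small admissible $r$
there is a unique map $F:D(0,1)\to\CC^2$, holomorphic in $\theta$, such
that
\begin{equation}\label{char}
\tau_\pm F=FT_\pm\ \hbox{ on }D_\pm(0,1),\qquad
|F-\psi_{l_0}\circ\Pi|\le r^{50s}.
\end{equation}
It is of class $C^1$. For every $l$, as $r\to0$ through admissible
values,
\begin{equation}\label{asym}
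F=\psi_l\circ\Pi+O(r^{l+1}),
\end{equation}
both uniformly on $D(0,1)$ and in $C^1(\TT^2)$.}

\medskip
{\it Proof of Proposition 3.3:} Let $l\ge l_0$. Then
$\psi_l^{-1}\tau_\pm\psi_l-T_\pm$ vanishes to order $l+1$ at $0$. On
$\Pi(D(\kappa,2))$ both $|\xi|$ and $|\eta|$ are comparable to $r$. So
for small $r$ these involutions lift to involutions $T_\pm+f_\pm$ with
$|f_\pm|\le r^{l-1}\le\kappa^{100}$. Let $K$ be given by Proposition
3.2, and put $F=\psi_l\circ\Pi\circ K$. The first two derivatives of
$\Pi$ in $(\omega,\theta)$ are $O(r^{-4s})$. Hence
$$F-\psi_l\circ\Pi=O(r^{(l-1)/2-4s})\quad\hbox{in }C^1,$$
and $F$ satisfies (\ref{char}).

Conversely, any solution of (\ref{char}) can be written as
$\psi_{l_0}\circ\Pi\circ\tilde K$, where $\tilde K$ solves (\ref{conj})
for the lifts with $l=l_0$, and
$|\tilde K-\id|\le Cr^{50s-1}\le\kappa^{10}$. This proves uniqueness. In
particular, any given $l\ge l_0$ produces the same $F$ as $l_0$ does
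when $r$ is small. Since $l$ can be taken arbitrarily large,
(\ref{asym}) follows. $\endpf$

\section{Proof of Theorem 1}

For each $(\alpha,s,\nu)$, fix a sequence of admissible radii $r_j$ with
$r_{j+1}<r_j/10$. Let $\psi$ be a marking of $M$. For large $j$, let
$F_j:\TT^2\to\CC^2$ be the restriction of the map in Proposition 3.3
with $r=r_j$. By Lemma 2.1 and (\ref{asym}), there is a real $\mu\ne0$
such that
\begin{equation}\label{torus}
F_j(\varphi,\theta)=\mu r_j\,
\big(e^{i(\varphi+\theta)},e^{i(\varphi-\theta)}\big)+O(r_j^2)
\quad\hbox{in }C^1(\TT^2).
\end{equation}
So $F_j$ takes its values in $(\CC^*)^2$, and we can define
\begin{equation}\label{H}
\HH_j(M,\psi)=\overline{\big\{(P\circ F_j,\ P\circ F_{j+1}):\
P\in\CC[\xi^{\pm1},\eta^{\pm1}]\big\}}\ \subset\
L^2(\TT^2)\oplus L^2(\TT^2).
\end{equation}
Passing to the other marking replaces $F_j(\varphi,\theta)$ by
$F_j(\varphi,\theta+\pi)$. This half-turn is the $\iota$ of Theorem 1.
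By (A) and Lemma 2.1, Theorem 1 is therefore a consequence of the
following statement. Its first half also shows that the tail of
(\ref{H}) does not depend on the coordinates (\ref{triple}).

\medskip
{\bf Proposition 4.1:} {\it Let $\psi$ and $\psi'$ be markings of $M$
and $M'$ with the same $T_\pm$. The formal conjugacy
$H=\psi'\circ\psi^{-1}$ converges if and only if
$\HH_j(M,\psi)=\HH_j(M',\psi')$ for all large $j$.}

\medskip
{\it Proof of Proposition 4.1:} Suppose that $H$ converges. By
(\ref{asym}), the map $H\circ F$ satisfies the conditions (\ref{char})
for $(M',\psi')$ when $r$ is small. Thus $F_j'=H\circ F_j$ for large
$j$. The linear part of $H$ is scalar. So for a small $d>0$, the
components of $H$ have no zeros in the Reinhardt domain
$$V=\{|\eta|/2<|\xi|<2|\eta|<d\}.$$
If $P$ is a Laurent polynomial, then $P\circ H$ is holomorphic in $V$.
It is therefore a limit of Laurent polynomials, uniformly on compact
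subsets of $V$. By (\ref{torus}), $F_j(\TT^2)\subset V$ for large $j$.
Hence $\HH_j(M',\psi')\subset\HH_j(M,\psi)$. The opposite inclusion is
obtained from $H^{-1}$.

Conversely, suppose that the spaces agree for all large $j$. For
integers $a,b\ge0$ and $g\in L^2(\TT^2)$, put
$$\ell_j^{ab}(g)=\frac1{8\pi^2}\int_{\TT^2}g\cdot
F_j^*\Big(\frac{d\xi\wedge d\eta}{\xi^{a+1}\eta^{b+1}}\Big).$$
For large $j$, the map $F_j$ is homotopic in $(\CC^*)^2$ to the leading
term in (\ref{torus}), which covers a standard torus twice. Holomorphic
$2$-forms on $(\CC^*)^2$ are closed. Hence, for a Laurent polynomial
$P$, the number $\ell_j^{ab}(P\circ F_j)$ is the coefficient of
$\xi^a\eta^b$ in $P$. Also, by (\ref{torus}),
\begin{equation}\label{cauchy}
|\ell_j^{ab}(g)|\le C\,(C/r_j)^{a+b}\,\|g\|_{L^2},
\end{equation}
with $C$ independent of $j,a,b$. By continuity, it follows that
$$\ell_j^{ab}(g)=\ell_{j+1}^{ab}(\tilde g)\quad\hbox{for all }
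(g,\tilde g)\in\HH_j(M,\psi).$$
Each component of $(F'_j,F'_{j+1})$ belongs to
$\HH_j(M',\psi')=\HH_j(M,\psi)$. So there is an index $j_1$, independent
of $a$ and $b$, such that the vector $\ell_j^{ab}(F'_j)\in\CC^2$ is the
same for all $j\ge j_1$.

We compute this vector by letting $j\to\infty$. Write
$H=\sum H_{ab}\xi^a\eta^b$. Fix $a,b$, and let $H_l$ be the Taylor
polynomial of $H$ of degree $l=a+b$. Applying (\ref{asym}) to both
surfaces, we get $F'_j=H_l\circ F_j+O(r_j^{l+1})$. Then (\ref{cauchy})
gives $\ell_j^{ab}(F'_j)=H_{ab}+O(r_j)$. We conclude that
$$H_{ab}=\ell_{j_1}^{ab}(F'_{j_1})\quad\hbox{for all }a,b\ge0 .$$
By (\ref{cauchy}) with $j=j_1$, the series $H$ converges. This proves
Proposition 4.1, and with it Theorem 1. $\endpf$

\medskip
{\bf Remark 4.2}: For the normal form $T_\pm$ itself we have $F=\Pi$.
Put $e_{ab}=e^{i(a+b)\varphi+i(a-b)\theta}$. Then $M$ is holomorphically
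equivalent to its formal normal form if and only if, for all large $j$,
the space $\HH_j(M)$ is the closed span of the pairs
$(r_j^{a+b}e_{ab},\ r_{j+1}^{a+b}e_{ab})$ with $a,b\in\ZZ$.

\section{Proofs of Theorem 2 and Corollary 3}

In this section $\alpha\in(0,\pi]$, $s\ge1$ and $\nu=\pm1$ are
arbitrary. By \S2 it is enough to construct the family $M_c$ in the
formal class of $T_\pm$. Let $J_0$ be the standard complex structure of
$\CC^2$, and let $B$ be the closed unit ball.

Choose positive numbers $t_k$, decreasing to $0$, such that
$$\omega_k=\alpha+\nu t_k^{2s}=2\pi p_k/q_k,$$
where the fractions are reduced and the denominators $q_k>0$ are
distinct. Near the curve $\xi\eta=t_k^2$ we take the branch of $t$ close
to $t_k$, and use the coordinates $y=\omega-\omega_k$ and
$\theta\in\CC/2\pi\ZZ$. Choose $d_k>0$ so small that the neighborhoods
$U_k=\{|y|<3d_k\}$ of these curves lie over discs in the $\xi\eta$-plane
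whose closures are disjoint, avoid $0$, and converge to $0$. We first
change the involution inside one $U_k$ without changing anything
outside.

\medskip
{\bf Lemma 5.1:} {\it Fix $k$ and put $m=2q_k$. For small real $a$ there
are a smooth integrable complex structure $J^a$ and a $J^a$-holomorphic
involution $\tau^a$, defined near $B\cup T_+(B)$ and depending smoothly
on $a$, with the following properties.

(I). $(J^a,\tau^a)=(J_0,T_+)$ if $a=0$. For every $a$, the same holds
outside the subset $\{|y|\le2d_k\}$ of $U_k$.

(II). $\rho$ is antiholomorphic for $J^a$, and $\tau^a$ preserves
$\xi\eta$.

(III). In suitable $J^a$-holomorphic coordinates on $U_k$, which agree
with $(y,\theta)$ for $|y|\le d_k$, we have
$\tau^a\rho\tau^a\rho=e^X\circ R$, where
$$X=(y+a\cos m\theta)\frac{\partial}{\partial\theta},\qquad
R(y,\theta)=(y,\theta+\omega_k).$$}

{\it Proof of Lemma 5.1:} We need only a bounded range of $\IM\theta$,
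on which all the maps below are defined when $a$ is small. Put
$S_\pm(y,\theta)=(y,\pm\omega_k/2-\theta)$. Since
$m\omega_k/2\in2\pi\ZZ$, the maps $S_\pm$ reverse the flow of $X$. By
(\ref{affine}), $\rho$ reverses it for real times, and
$\rho S_+\rho=S_-$. Therefore
$$\tilde\tau=e^{X/2}\circ S_+$$
is a holomorphic involution. It preserves $y$, it equals $T_+$ when
$a=0$, and
$$\tilde\tau\rho\tilde\tau\rho=e^{X/2}S_+e^{-X/2}S_-=e^XR .$$

Away from $y=0$, this involution is conjugate to $T_+$. To see this,
define for $|y|\ge d_k/2$
$$\phi(y,\theta)=\Big(Y,\ \int_0^\theta
\frac{Y\,d\vartheta}{y+a\cos m\vartheta}\Big),\qquad
Y=y\sqrt{1-a^2/y^2}.$$
The integrand has mean value $1$. So the second component of $\phi$
differs from $\theta$ by an odd function of period $2\pi/m$. Hence
$\phi$ is well defined, and it commutes with $S_+$ and with $\rho$. It
sends $X$ to $y\,\partial/\partial\theta$. Thus
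$\phi\tilde\tau=T_+\phi$. Moreover $\phi=\id$ when $a=0$.

Let $\chi$ be a smooth real function of $|y|$, equal to $0$ for
$|y|\le d_k$ and to $1$ for $|y|\ge2d_k$. For small $a$, the map
$$G=\id+\chi\cdot(\phi^{-1}-\id)$$
is a diffeomorphism onto its image. It commutes with $\rho$, and its
first component $G^1$ depends on $y$ alone. On $U_k$ put $J^a=G^*J_0$
and $\tau^a=G^{-1}\tilde\tau G$. Then $\tau^a$ preserves $y$. For
$|y|\ge2d_k$ we have $G=\phi^{-1}$, so that $J^a=J_0$ and $\tau^a=T_+$.
We extend them by $J_0$ and $T_+$ outside $U_k$. Properties (I)--(III)
follow, the coordinates in (III) being $G$. $\endpf$

\medskip
Denote the objects of Lemma 5.1 by $J_k^a$ and $\tau_k^a$. The map $G^1$
also defines a complex structure on the $\xi\eta$-plane, standard
outside the $k$-th disc, for which $\xi\eta$ is a $J_k^a$-holomorphic
map. Choose $a_k>0$ so small that, for $0\le a\le a_k$, each of these
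three objects differs from its value at $a=0$ by at most $2^{-k}$ in the
$C^k$ norm. For $c\in[0,1]^{\NN}$, define on $B$
\begin{equation}\label{sum}
J_c=J_0+\sum_k(J_k^{c_ka_k}-J_0),\qquad
\tau_c=T_++\sum_k(\tau_k^{c_ka_k}-T_+).
\end{equation}
The terms have disjoint supports. The series converge in $C^\infty$, and
their sums depend continuously on $c$. The differences $J_c-J_0$ and
$\tau_c-T_+$ vanish to infinite order on $\{\xi\eta=0\}$. In a fixed
neighborhood of $0$, the structure $J_c$ is integrable, $\tau_c$ is a
$J_c$-holomorphic involution, and $\rho$ is antiholomorphic for $J_c$.
Indeed, these statements hold off $\{\xi\eta=0\}$ by Lemma 5.1, and so
everywhere by continuity.

By the Newlander-Nirenberg theorem [NN], there is a smooth holomorphic
chart $\Theta_c$ for $J_c$ near $0$, with $\Theta_c(0)=0$ and
$d\Theta_c(0)=\id$. Replacing it by $(\Theta_c+\rho\Theta_c\rho)/2$, we
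make it commute with $\rho$. Then $\Theta_c\tau_c\Theta_c^{-1}$ is a
holomorphic involution of the form (\ref{triple}). We let $M_c$ be the
real analytic surface attached to it by (A).

\medskip
{\bf Lemma 5.2:} {\it $(M_c,0)$ and $(M_{c'},0)$ are holomorphically
equivalent if and only if $c_k=c'_k$ for all large $k$.}

\medskip
{\it Proof of Lemma 5.2:} If the sequences eventually agree, then
$(J_c,\tau_c)=(J_{c'},\tau_{c'})$ near $0$. So
$\Theta_{c'}\Theta_c^{-1}$ is a real holomorphic conjugacy.

For the converse, put $\sigma_c=\tau_c\rho\tau_c\rho$. Consider a
periodic orbit of $\sigma_c$ that lies near $0$ and has minimal period
$q$. Call the complex determinant of $d\sigma_c^q$ at a point of the
orbit its {\it multiplier}. Since $\sigma_c$ preserves $\xi\eta$, the
orbit either avoids all the $U_k$ or lies in one of them.

In the first case $\sigma_c$ agrees to first order along the orbit with
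$T_+T_-$, which preserves $d\xi\wedge d\eta$. So the multiplier is $1$.

In the second case we use the coordinates of Lemma 5.1 (III), with
$a=c_ka_k$. There $\sigma_c=e^XR$ preserves both $y$ and $X$. Hence the
multiplier is $1$ unless $X$ vanishes on the orbit. The zeros of $X$
form the smooth curve $y=-a\cos m\theta$. They have minimal period $q_k$
and multiplier
\begin{equation}\label{mult}
\exp(-q_k\,m\,a\sin m\theta).
\end{equation}
Near a point where (\ref{mult}) is not $1$, this curve is thus exactly
the fixed point set of $\sigma_c^{q_k}$.

Call an orbit of minimal period $q$ {\it distinguished} if its
multiplier is not $1$, and if its points are critical for the multiplier
as a function on the curve of fixed points of $\sigma_c^q$. Holomorphic
conjugacies preserve this notion. Recall that the $q_k$ are distinct. By
(\ref{mult}), distinguished orbits of period $q_k$ exist only if
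$c_k>0$. In that case they consist of the points where $y=0$ and
$\cos m\theta=0$, and their multipliers are
$$\exp(\pm2q_k^2a_kc_k).$$
At these points $\theta$ is real, so $|\xi|=|\eta|=t_k$. Hence these
orbits converge to $0$ as $k\to\infty$.

If $M_c$ and $M_{c'}$ are equivalent, then $\sigma_c$ and $\sigma_{c'}$
are holomorphically conjugate near $0$. For large $k$ with $c_k>0$, the
conjugacy is defined near the distinguished orbits of period $q_k$, and
it preserves their multipliers. Thus $c_k'=c_k$. The inverse conjugacy
gives the same conclusion for large $k$ with $c'_k>0$. $\endpf$

\medskip
{\it Proof of Theorem 2:} Since $J_c-J_0$ vanishes to infinite order at
$0$, the Taylor series of $\Theta_c$ is a real formal power series in
$(\xi,\eta)$ alone. It conjugates $T_+$ to
$\Theta_c\tau_c\Theta_c^{-1}$. So every $M_c$ lies in the prescribed
formal class.

As in (\ref{sum}), the structures on the $\xi\eta$-plane add up to a
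smooth complex structure. Let $g(I)=I+O(|I|^2)$ be a holomorphic
coordinate for it near $0$. Then $g(\xi\eta)$ is $J_c$-holomorphic, and
it is invariant under both $\tau_c$ and $\rho\tau_c\rho$. By (B), $M_c$
can be holomorphically flattened.

It remains to choose $\Theta_c$ in a Borel way. Let $Z_n$ be the set of
pairs $(c,\Theta)$ in which $\Theta$ is a smooth $J_c$-holomorphic map
from the open ball of radius $1/n$ to $\CC^2$, with
$$|\Theta|\le1,\quad\Theta(0)=0,\quad d\Theta(0)=\id,\quad
\Theta\rho=\rho\Theta .$$
The structures $J_c$ form a compact family in $C^\infty$. By interior
elliptic estimates, $Z_n$ is compact in $[0,1]^{\NN}\times C^\infty$. A
continuous map from a compact metric space to a metric space has a Borel
section over its image. The projections of the $Z_n$ cover
$[0,1]^{\NN}$. Using for each $c$ the least possible $n$, we obtain a
Borel map $c\mapsto\Theta_c$. By the formula in (A), the Taylor
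coefficients of $M_c$ are continuous functions of those of $\Theta_c$.
Together with Lemma 5.2, this proves Theorem 2. $\endpf$

\medskip
{\it Proof of Corollary 3:} Let $\gamma<1/2$. By [MW], [Mos] and [HY1],
the holomorphic class of a surface is determined by a formal normal
form, which is unique up to a finite group and is computed recursively
from the Taylor coefficients. Choosing the lexicographically least of
these finitely many normal forms gives a complete set of invariants.

Let $\gamma>1/2$, and let $\mathcal I$ be a Borel map into $\CC^{\NN}$
that is constant on holomorphic classes. The function
$c\mapsto\mathcal I(M_c)$ is unchanged when finitely many $c_k$ are
altered. By Kolmogorov's zero-one law, it is constant almost everywhere
for the product Lebesgue measure. But every class of $E_1$ has measure
zero. So $\mathcal I$ takes equal values on inequivalent surfaces. This
proves (I).

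A theorem of Kechris-Louveau [KL] states that $E_1$ has no Borel
reduction to the orbit relation of a Borel action of a Polish group.
Since $c\mapsto M_c$ is a Borel reduction of $E_1$, (II) follows.

For (III), one reduction is again given by Theorem 2. For the other,
compute $F_j$ by the iteration of \S3 with $l=l_0$. Put $\HH_j=\{0\}$
for the finitely many $j$ for which its smallness hypothesis fails at
$r_j$ or $r_{j+1}$, or for which (\ref{H}) is undefined. Code $\HH_j$ by
the matrix of the orthogonal projection onto it. The markings, the
iteration and the projections are all obtained by countably many
algebraic operations and limits, and so they are Borel functions of $M$.
Let $x_n(M)$ be the unordered pair of sequences
$(\HH_j(M,\psi))_{j\ge n}$, taken over the two markings $\psi$. These
pairs lie in a standard Borel space, which we embed in $[0,1]$. By
Theorem 1, $M\mapsto(x_n(M))_n$ is a Borel reduction to $E_1$. $\endpf$

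\medskip
{\bf Remark 5.3}: The submanifolds $M_c\times\CC^{n-1}$ have codimension
two in $\CC^{n+1}$, and two of them are equivalent only if the
corresponding surfaces are. Indeed, $M_{c'}$ contains no complex curve.
So the $\CC^2$-component of an equivalence is constant on
$\{p\}\times\CC^{n-1}$ for every $p\in M_c$, and hence for every $p$
near $0$. It therefore defines an equivalence from $M_c$ to $M_{c'}$.
The same holds for the $N$-dimensional submanifolds
$M_c\times\RR^{N-2}\subset\CC^N$, by the proof of Lemma 5.2 applied to
$\sigma_c\times\id$. Thus there is no complete set of invariants in
either of these settings.

\medskip
{\bf Remark 5.4}: For non-exceptional $\gamma$, the family $M_c$ varies
the connection spaces independently. Choose
$U_k\subset\{3r_{k+1}<|t|<r_k/3\}$, and mark $M_c$ by the Taylor series
of $\Theta_c$. By (\ref{char}), $F_j=\Theta_c\circ\Pi$ for large $j$. Fix
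$c$ and $c'$, and let $j$ be large with $c_j=c_j'$. Then
$\Theta_{c'}\Theta_c^{-1}$ is holomorphic on the Reinhardt domain
$$\{r_{j+1}/2<|\xi|,|\eta|<2r_j,\ \ 1/2<|\xi/\eta|<2\},$$
which contains the $j$-th and $(j+1)$-st tori. The same is true with $c$
and $c'$ exchanged. The first half of the proof of Proposition 4.1 now
gives $\HH_j(M_c)=\HH_j(M_{c'})$, whatever the other coordinates of $c$
and $c'$ are.

\end{document}
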